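\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\MR}{\mathcal M_{\mathcal R}}

\begin{document}
\title{Sharp weighted bounds for the planar strong maximal function for every $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact dependence on the $A_p$ constant of the $L^p(w)$ norm of the strong maximal function in the plane, for every $1<p<\infty$. It is $[w]_{A_p}^{1/(p-1)}\log^{1/p}(e[w]_{A_p})$. The upper bound follows from a two-weight inequality in which one of the weights is arbitrary. In dimension $d$ we show that a logarithm of power $(d-1)/p$ is necessary, and we lower the exponent in the upper bound of Ombrosi and Rey.
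\end{abstract}
\maketitle

\section{Introduction}

Write $\cR$ for the family of axis-parallel rectangles in $\mathbb R^d$, and $g_R$ for the average of $g$ over $R$. The strong maximal function and its weight constants are
\[
\MR f=\sup_{R\in\cR}|f|_R\ind_R,\qquad
[w,\sigma]_{A_p}=\sup_{R\in\cR}w_R\,\sigma_R^{p-1},\qquad
[w]_{A_p}=[w,w^{1-p'}]_{A_p}.
\]
For $d=1$, Buckley \cite{Buckley} proved that the norm of $\MR$ on $L^p(w)$ is $O([w]_{A_p}^{1/(p-1)})$, and that this is optimal. Applying his theorem in each variable gives the exponent $d/(p-1)$. Luque, P\'erez and Rela \cite[Section 5]{LPR} asked whether the one-dimensional bound persists.

Lerner \cite{Lerner} showed that it does not: for $d=p=2$ the norm can be as large as $[w]_{A_2}\sqrt{\log[w]_{A_2}}$. In the other direction, Ombrosi and Rey \cite{OR} lowered the exponent to
\begin{equation}\label{eq:OR}
\frac d{p-1}-\frac{\lfloor d/2\rfloor}{2p(p-1)}.
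\end{equation}
We settle the planar problem in the whole range of $p$, including the power of the logarithm.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, $d=2$ and $[w]_{A_p}<\infty$. Then
\[
\|\MR f\|_{L^p(w)}\lesssim_p[w]_{A_p}^{\frac1{p-1}}\log^{\frac1p}(e[w]_{A_p})\,\|f\|_{L^p(w)}.
\]
\end{theorem}

The next result extends Lerner's lower bound to all $p$ and $d$. It shows that Theorem~\ref{thm:main} is sharp for every $p$.

\begin{theorem}\label{thm:lower}
Let $1<p<\infty$ and $d\ge2$. For every large $A$ there is a weight on $\mathbb R^d$ with $[w]_{A_p}\le A$ and
\[
\|\MR\|_{L^p(w)\to L^p(w)}\gtrsim_{p,d}A^{\frac1{p-1}}(\log A)^{\frac{d-1}p}.
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $\sigma=w^{1-p'}$ of a two-weight estimate.

\begin{theorem}\label{thm:two}
Let $1<p<\infty$, $d=2$ and $[\sigma]_{A_{p'}}<\infty$. For every weight $w$,
\[
\int\MR(f\sigma)^pw\lesssim_p[w,\sigma]_{A_p}\,[\sigma]_{A_{p'}}\log(e[\sigma]_{A_{p'}})\int|f|^p\sigma .
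\]
\end{theorem}

For cubes, Hyt\"onen and P\'erez \cite{HP} proved this with $[\sigma]_{A_\infty}$ in place of $[\sigma]_{A_{p'}}$ and with no logarithm.

The proof has three steps. The first is a weighted Carleson embedding for sparse families. As in \cite{OR}, it uses that crossing dyadic rectangles generate a product structure. The second step compares the $w$-measure of a union of rectangles with its area. A selection in the spirit of C\'ordoba and Fefferman \cite{CF} reduces this to a martingale energy, which we estimate with a discrete form of Tanaka's formula \cite[Chapter VI]{RY}. This proves Theorem~\ref{thm:two} when $f$ is an indicator function. The third step passes to general $f$ without loss. We show that the estimate for $f=\ind_E$ gains a power of $\lambda$ on suitable rectangles where $E$ has $\sigma$-density about $\lambda$.

For $d\ge3$ we do not determine the exact order. Corollary~\ref{cor:high} replaces \eqref{eq:OR} by $\lceil d/2\rceil/(p-1)$, up to logarithms, and we expect Theorem~\ref{thm:lower} to give the true order. The proofs of the three theorems close the next section.

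\section{The two-weight estimate and its applications}

By the one-third trick (see \cite[Theorem 6.1]{LPW}), monotone convergence and rescaling, it suffices to prove Theorem~\ref{thm:two} in the following model, uniformly in $N_0$. An \emph{interval} is a dyadic subinterval of $[0,1)$ of length at least $2^{-N_0}$. It is \emph{minimal} if its length is $2^{-N_0}$. A \emph{rectangle} is a product of two intervals, and $M$ is the maximal operator over rectangles. The operator $M_\Omega$ uses only rectangles contained in $\Omega$.

All functions are nonnegative, and $g(F)=\int_Fg$. We put $g_I(y)=g_{I\times J}$, where $J$ is the minimal interval containing $y$. For $Q=I\times J$, let $Q_\pm=I_\pm\times J$, where $I_\pm$ are the halves of $I$. Let $\widehat Q=\widehat I\times J$, where $\widehat I$ is the parent of $I$, with $\widehat I=I$ if $I=[0,1)$.

We normalize $w$ so that $w_R\le\sigma_R^{1-p}$ for all $R$. Fix $\delta>0$, small in terms of $p$, and put $q=1+\delta$. Fix $B\ge[\sigma]_{A_{p'}}$, large in terms of $p$ and $\delta$. Constants may depend on $p$ and $\delta$, but not on $B$. Let $\cK$ be the best constant in $\int M(f\sigma)^pw\le\cK\int f^p\sigma$. It is finite, since there are finitely many rectangles. Set
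\[
L=\log B,\qquad \Lambda=BL+\cK/B .
\]
We shall prove that $\cK\lesssim\Lambda$. For large $B$ this gives $\cK\lesssim BL$.

We use three known facts. Iterating Buckley's theorem gives
\begin{equation}\label{eq:crude}
\|M\|_{L^s(\sigma^{1-s})\to L^s(\sigma^{1-s})}\le B^3\quad(s=p,q),\qquad
\sigma(\{M\ind_F\ge\tfrac12\})\lesssim B^{2p}\sigma(F).
\end{equation}
By Jensen's inequality $\sigma_R\le B(\sigma^{1/2})_R^2$, so the unweighted $L^2$ bound for $M$ gives
\begin{equation}\label{eq:FW}
\int M_\Omega\sigma\lesssim B\sigma(\Omega).
\end{equation}
Finally, \cite[Theorem 1.2]{LPR} gives the reverse H\"older inequality
\begin{equation}\label{eq:RH}
(\sigma^{1+c_p/B})_R\le2\sigma_R^{1+c_p/B},\qquad c_p=2^{-p'-2}.
\end{equation}

\begin{definition}
A sequence $\nu$, indexed by rectangles or by intervals, is \emph{sparse} if there are functions $\chi_R\ge0$ supported in $R$ with $\sum_R\chi_R\le1$ and $\int\chi_R=\nu(R)|R|$. Its \emph{height} is $h_\nu=\sum_R\nu(R)\ind_R$.
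\end{definition}

Let $h^{(k)}_{\nu,R}(z)$ be the sum of $\nu(R_1)\cdots\nu(R_k)$ over all chains $z\in R_k\subseteq\dots\subseteq R_1\subseteq R$. If $\nu$ is sparse, then $\sum_{Q\subseteq R}\nu(Q)\sigma(Q)\lesssim B\sigma(R)$ by \eqref{eq:FW}. Iterating this, we get
\begin{equation}\label{eq:chains}
\int_Rh^{(k)}_{\nu,R}\,\sigma\lesssim_kB^k\sigma(R).
\end{equation}

\begin{lemma}\label{lem:product}
Let $R=I\times J$. Let $\beta$ be sparse on the subintervals of $J$, and let $\alpha_0,\alpha_1,\dots$ be sparse on the subintervals of $I$. Put $s(y)=\lfloor\log_2(1+h_\beta(y))\rfloor$. Then
\[
\int_R\big(2^{s(y)}h_{\alpha_{s(y)}}(x)\big)^k\sigma\lesssim_kB^k\sigma(R).
\]
\end{lemma}

\begin{proof}
In one variable any $k$ intervals through a point can be ordered as a chain. So on the set where $s(y)\le3$, it suffices to apply \eqref{eq:chains} to the four sequences $I'\times J\mapsto\alpha_s(I')$.

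Give $J'\subseteq J$ the label $s\ge4$ if $\sum_{J'\subseteq J''\subseteq J}\beta(J'')\in(2^{s-2},2^{s-1}]$. Put $\nu(I'\times J')=\alpha_s(I')\beta(J')$ if $J'$ has label $s$, and $\nu=0$ otherwise. Multiplying the corresponding functions $\chi$ shows that $\nu$ is sparse. If $s(y)=s\ge4$, the intervals through $y$ with label $s$ have $\beta$-mass at least $2^{s-2}-1\ge2^{s-3}$. Thus $h^{(k)}_{\nu,R}(x,y)\ge k!^{-2}(2^{s-3}h_{\alpha_s}(x))^k$, and \eqref{eq:chains} applies again.
\end{proof}

\begin{theorem}\label{thm:embedding}
For every $g$,
\[
\int\max_R\,(g\sigma)_R^q\,\sigma_R^{1-q}\ind_R\lesssim BL\int g^q\sigma .
\]
\end{theorem}

\begin{proof}
Linearize the maximum with disjoint sets $E_R\subseteq R$, and put $\nu(R)=|E_R|/|R|$. Fix an integer $k$ with $1+2/k<q$. For a set $E$ and $0<\lambda<1$, let $\mathcal F$ be the family of rectangles with $\sigma(E\cap R)>\lambda\sigma(R)$. We shall prove that
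\begin{equation}\label{eq:rwt}
\sum_{R\in\mathcal F}\nu(R)\sigma(E\cap R)\lesssim t\log t\;\sigma(E),\qquad t=C\lambda^{-1/k}B .
\end{equation}
It follows that $\sum_{\mathcal F}\nu(R)\sigma(R)\lesssim\lambda^{-1-2/k}BL\,\sigma(E)$. This is a restricted weak-type bound for $g\mapsto((g\sigma)_R/\sigma_R)_R$, and interpolation with $L^\infty$ gives the theorem.

For $\xi\in[0,1)$ let $E_R^\xi$ be the vertical section of $E_R$ at $\xi$. The sequence $\beta_\xi(J)=\sum_I|E^\xi_{I\times J}|/|J|$ is sparse. For $R=I\times J$ with $\nu(R)>0$, let $\beta_R$ be the average of $\beta_\xi$ over $(\xi,\eta)\in E_R$, restricted to the subintervals of $J$. It is sparse too. Put $s_R(y)=\lfloor\log_2(1+h_{\beta_R}(y))\rfloor$.

Fix $R_0=I_0\times J_0$ and $s\ge0$. For $I\subseteq I_0$ define
\[
\chi_I(\xi)=2^{-s-2}\sum_{J\supseteq J_0}\frac{|E^\xi_{I\times J}|}{|J|}\,
\ind\Big\{\sum_{J_0\subseteq J'\subseteq J}\beta_\xi(J')\le2^{s+2}\Big\}.
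\]
Then $\sum_I\chi_I\le1$, so these functions define a sparse sequence $\alpha_{R_0,s}$. Let $(x,y)\in R_0$. Suppose that $R=I\times J$ satisfies $I\subseteq I_0$, $J\supseteq J_0$ and $s_R(y)=s$. By Chebyshev's inequality, the indicator above equals one on at least half of $E_R$. Hence
\begin{equation}\label{eq:outside}
\sum\{\nu(R):x\in I\subseteq I_0,\ J\supseteq J_0,\ s_R(y)=s\}\le2^{s+3}h_{\alpha_{R_0,s}}(x).
\end{equation}

Call $z=(x,y)\in R$ \emph{regular} for $R$ if, with $s=s_R(y)$,
\[
h^{(k)}_{\nu,R}(z)\le t^k,\qquad 2^s\le t,\qquad 2^sh_{\alpha_{R,s}}(x)\le t .
\]
If $C$ is large, \eqref{eq:chains} and Lemma~\ref{lem:product} show that the other points of $R$ have $\sigma$-measure at most $\lambda\sigma(R)/2$. Only $O(\log t)$ values of $s$ occur. So \eqref{eq:rwt} will follow once we show, for fixed $z$ and $s$, that the rectangles for which $z$ is regular and $s_R(y)=s$ have $\nu$-mass $O(t)$.

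Order these rectangles by decreasing $|I|$, and then by decreasing $|J|$. For each of them, the later ones not contained in it have mass at most $8t$, by \eqref{eq:outside}. Let $h$ be the mass of those contained in the first one. Their weakly increasing $k$-tuples have mass at least $h^k/k!$. The tuples which are not chains have mass at most $8kt\,h^{k-1}$. Thus $h^k/k!\le t^k+8kt\,h^{k-1}$, and $h\lesssim t$.
\end{proof}

\begin{corollary}\label{cor:size}
For $m\in\mathbb Z$, let $\Omega_m$ be a union of rectangles with $(g\sigma)_R\gtrsim2^m$ and $\sigma_R\le2^m/\lambda$. Put $U=\bigcup_m\Omega_m$. Then
\[
\sum_m2^m|\Omega_m|\lesssim\lambda^{-\delta}BL\int g^q\sigma,\qquad
\sigma(\{M\ind_U\ge\tfrac12\})\lesssim\lambda^{-q}B^{4p+2}\int g^q\sigma .
\]
\end{corollary}

\begin{proof}
For these rectangles $(g\sigma)_R^q\sigma_R^{1-q}\gtrsim\max(\lambda^\delta2^m,\lambda^q\sigma_R)$. This gives the first bound. For the second, let $F$ be the union of the sets $R\cap\{\sigma\le2\sigma_R\}$. It fills half of each $R$, and $\sigma(F)\le2\int\max\sigma_R\ind_R\lesssim\lambda^{-q}BL\int g^q\sigma$. Now apply the second part of \eqref{eq:crude} twice.
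\end{proof}

We next estimate the $w$-measure of a union of rectangles. Call a nonnegative function $v$ on rectangles a \emph{supermartingale} if $2v(Q)\ge v(Q_+)+v(Q_-)$. Its \emph{energy} at $Q=I\times J$ is
\[
e_v(Q)=\Big(\frac{v(Q_+)-v(Q_-)}{2v(Q)}\Big)^2+\frac{2v(Q)-v(Q_+)-v(Q_-)}{2v(Q)},
\]
with $e_v(Q)=1$ if $I$ is minimal.

\begin{lemma}\label{lem:select}
Let $v_1,\dots,v_k$ be supermartingales, $v=\min_iv_i$ and $0<\varepsilon\le1/2$. Let $\omega$ be a measure and $\cA$ a family of rectangles with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\omega(Q)\le|Q|$ for $Q\in\cA$.
\item If $\widehat Q\in\cA$, $\omega(Q)>0$ and $v(Q)\ge1-\varepsilon$, then $Q\in\cA$.
\item $\omega$ is carried by the rectangles $R\in\cA$ with $v(R)\ge1$.
\end{enumerate}
Then for each $I$ there is a disjoint family $\cJ(I)$ of intervals $J$, satisfying $\omega(I\times J)>0$ and $v(I\times J)\ge1-\varepsilon$, such that
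\[
\|\omega\|\lesssim\varepsilon^{-2}\sum_I\sum_{J\in\cJ(I)}|I\times J|\sum_ie_{v_i}(I\times J).
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the largest value of the triple sum over such families, and put $t_j=1-\varepsilon/(j+1)$. At stage $j=1,2,\dots$, go through the rectangles $R=I\times J\in\cA$ with $v(R)\ge t_j$, in order of decreasing $|J|$. If the mass remaining in $R$ exceeds $2^{-j}|R|$, select $R$, call that remaining measure $\omega^R$, and remove it. After stage $j\ge0$, the mass remaining in any $Q\in\cA$ with $v(Q)\ge t_j$ is at most $2^{-j}|Q|$. By (iii), $\omega=\sum\omega^R$.

Let $R=I\times J$ be selected at stage $j$, and put $\eta=t_j-t_{j-1}$. Call $I'\times J\subseteq R$ \emph{active} if every $Q=I''\times J$ with $I'\subseteq I''\subseteq I$ satisfies
\[
\omega^R(Q)>0,\qquad(1-\eta)v_i(R)\le v_i(Q)\le2v_i(R)\quad\text{for all }i.
\]
Active rectangles have $v\ge t_{j-1}$, and by (ii) they belong to $\cA$. So they satisfy $\omega^R(Q)\le2^{1-j}|Q|$.

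Bisect $I$ repeatedly, and stop at the first rectangle which is inactive or has minimal first side. Stopped rectangles satisfy $\omega^R(Q)\le2^{2-j}|Q|$. Hence those with $\omega^R(Q)>0$ cover a quarter of $R$. Each of these is either active with minimal first side, or satisfies $|v_i(Q)-v_i(R)|\ge\eta v_i(R)$ for some $i$. Apply Chebyshev's inequality in $L^2$ to the martingale part of the stopped $v_i$, and in $L^1$ to its decreasing part. This gives
\[
|R|\lesssim\eta^{-2}\sum_{Q\text{ active}}|Q|\sum_ie_{v_i}(Q).
\]

Suppose that $R_1$ is selected before $R_2$ at the same stage, and that $I'\times J_1$ and $I'\times J_2$ are active for them. If $J_1$ met $J_2$, then $I'\times J_2\subseteq R_1$ would carry no $\omega^{R_2}$-mass. So $J_1$ and $J_2$ are disjoint. The mass removed at stage $j$ is therefore $O(2^{-j}j^4\varepsilon^{-2}\mathcal E)$, and we sum over $j$.
\end{proof}

The energy is easy to bound when the averages over rows are truncated.

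\begin{corollary}\label{cor:rows}
Let $\mu\le\sigma$, $a>0$ and $D\ge2$. Let $U$ be a union of rectangles $I\times J$ with $\int_J\min(\mu_I(y),Da)\,dy\ge a|J|$. Then $a^pw(U)\lesssim\log D\int\mu$.
\end{corollary}

\begin{proof}
Put $X_I(y)=\min(\mu_I(y)/a,D)$ and $v(I\times J)=|J|^{-1}\int_JX_I$. Apply Lemma~\ref{lem:select} with $\varepsilon=1/2$, $\cA=\{v\ge1/2\}$ and $\omega=(a/2)^{p-1}w\ind_U$. Write $\Delta_I=|X_{I_+}-X_{I_-}|/2$. By Cauchy--Schwarz, the quadratic parts of the energies add up to $O(\sum_I|I|\int\Delta_I^2/(1+X_I)\,dy)$. The other parts, together with the terms with $I$ minimal, telescope to $O(a^{-1}\int\mu)$.

Let $\Phi(0)=\Phi'(0)=0$ and $\Phi''(s)=\ind_{[0,D]}(s)/(1+s)$, so that $\Phi(s)\le s\log(1+D)$. If $\mu_{I_\pm}(y)/a=\xi\pm b$, then
\[
\frac{\Phi(\xi+b)+\Phi(\xi-b)}2-\Phi(\xi)=\frac12\int(|b|-|s-\xi|)_+\Phi''(s)\,ds\ge\frac{\Delta_I^2}{4(1+X_I)}.
\]
Here we kept only the range $\xi-|b|\le s\le\xi-|b|+\Delta_I$. The left side telescopes in $I$, and the result follows.
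\end{proof}

Without truncation we need a finer estimate. For $u>0$ put $\psi_Q=(u(Q_+)-u(Q_-))/u(Q)$, with $\psi_Q=0$ if the first side of $Q$ is minimal.

\begin{lemma}\label{lem:energy}
Suppose that $u>0$, $Mu\le Pu$ and $2\le\Gamma\le P$. Let $\Omega$ be a union of rectangles, and put $T=\int M_\Omega u$ and $\ell=\log P$. For $m_0\le m<m_0+r$ let $\Omega_m\subseteq\Omega$. For each $I$ let $\cJ_m(I)$ be a disjoint family of intervals $J$ such that
\[
I\times J\subseteq\Omega_m,\qquad u_{I\times J}\ge2^m,\qquad u_{I\times J'}\le\Gamma2^m\ \text{ whenever }I\times J\subseteq I\times J'\subseteq\Omega .
\]
Then the numbers $\mathcal E_m=2^m\sum_I\sum_{J\in\cJ_m(I)}|I\times J|\psi_{I\times J}^2$ satisfy
\[
\sum_m\mathcal E_m\lesssim\Gamma\sum_m2^m|\Omega_m|+\Gamma\ell\,V,\qquad V=(r+\ell)u(\Omega)+\ell T/r .
\]
\end{lemma}

\begin{proof}
\emph{Local time.} Let $\Psi(I,y)$ be the maximum of $u_{I\times J}$ over $J\ni y$ with $I\times J\subseteq\Omega$. Let $J^*$ be a maximizer and $\psi^*=\psi_{I\times J^*}$. If there is no such $J$, put $\Psi=\psi^*=0$. Fix $y$ and let $I$ shrink to a point $x$. Each step of $\Psi$ is a symmetric step to $\Psi(1\pm\psi^*)=u_{I_\pm\times J^*}$, followed by an upward jump. We regard the initial value as a jump from $0$. Let $\pi(S)$ be the total length of $S\subseteq(0,\infty)$ traversed by jumps, integrated in $(x,y)$. For $\Omega'\subseteq\Omega$ define
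\[
Z_{\Omega'}(s)=\frac12\sum_I|I|\int_{\{y:\,I\times\{y\}\subseteq\Omega'\}}(\Psi|\psi^*|-|s-\Psi|)_+\,dy .
\]
We shall use the elementary bound
\begin{equation}\label{eq:elem}
\Psi|\psi^*|^2\le4\int_\Psi^{2\Psi}(\Psi|\psi^*|-|s-\Psi|)_+\frac{ds}s .
\end{equation}

Let $\Psi_{\rm f}(x,y)$ be the final value of $\Psi$. Telescoping $(\Psi-s)_+$ gives Tanaka's formula
\begin{equation}\label{eq:tanaka}
\int(\Psi_{\rm f}-s)_+=Z_\Omega(s)+\pi([s,\infty)).
\end{equation}
Next telescope $(s-\Psi)_+$, starting at the first $I$ with $I\times\{y\}\subseteq\Omega'$ and $\Psi>s/2$. Earlier steps do not contribute to $Z_{\Omega'}(s)$. Since $Mu\le Pu$, all later jumps start above $s/(2P^2)$. Therefore
\begin{equation}\label{eq:local}
Z_{\Omega'}(s)\le s\,|\Omega'\cap\{M_\Omega u>s/2\}|+\pi([s/(2P^2),s]).
\end{equation}
The total mass of $\pi$ is $\int\Psi_{\rm f}\le T$, so $\int_0^\infty Z_\Omega(s)\,ds/s\lesssim\ell T$.

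Put $h=\lceil\log_2\Gamma\rceil+1$ and $m_1=m_0+r+h$. Choose $s_1\in[2^{m_1},2^{m_1+r}]$ with $Z_\Omega(s_1)\lesssim\ell T/r$, and put $s_0=2^{m_0}/(2P^2)$. The one-dimensional weak-type inequality gives $s|\{\Psi_{\rm f}>s\}|\le u(\Omega)$. Subtracting \eqref{eq:tanaka} at $s_1$ from \eqref{eq:tanaka} at $s_0$, we obtain
\begin{equation}\label{eq:pi}
\pi([s_0,2^{m_1}])\le\int_{s_0}^{s_1}|\{\Psi_{\rm f}>s\}|\,ds+Z_\Omega(s_1)\lesssim V .
\end{equation}

\emph{Oscillation.} Fix $I$ and $k$. Partition $\{y:\Psi(I,y)>0\}$ into the maximal intervals $J$ with $I\times J\subseteq\Omega$ and $u_{I\times J}\ge2^k$, and the remaining minimal intervals. Let $\psi^{(k)}(I,y)=\psi_{I\times J}$, where $J$ is the cell containing $y$. This is a martingale in $k$ for the measure $u_I(y)\,dy$. Put
\[
Y_k=\sum_I|I|\int_{\{\Psi>0\}}|\psi^{(k)}|^2u_I(y)\,dy .
\]

Consider the intervals $J'$ with $I\times J'\subseteq\Omega$ and $u_{I\times J'}\ge2^m$ which are unions of cells of partition $m+h$. Let $o(y)$ be the maximum of $|\psi_{I\times J'}-\psi^{(m)}(I,y)|$ over such $J'\ni y$, or zero if there are none. The superlevel sets of $o$ are unions of such intervals. With Doob's inequality this gives
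\[
2^m\int o^2\,dy\le\int o^2u_I\,dy\le4\int|\psi^{(m+h)}-\psi^{(m)}|^2u_I\,dy .
\]
On at least half of each $J\in\cJ_m(I)$ we have $2^m\le\Psi<2^{m+h}$. At such points both $J$ and $J^*$ compete in the definition of $o$, so $|\psi_{I\times J}|\le|\psi^*|+2o$. By \eqref{eq:elem},
\begin{equation}\label{eq:star}
\mathcal E_m\lesssim\int_{2^m}^{2^{m+h+1}}Z_{\Omega_m}(s)\frac{ds}s+Y_{m+h}-Y_m .
\end{equation}

The process $u_I(y)\ind_{\{\Psi>0\}}$ has only one jump, which starts at $0$. The arguments for \eqref{eq:tanaka} and \eqref{eq:local} show that its local time is at most $\min(u(\Omega),s|\{M_\Omega u>s/2\}|)$. In particular $\sup_kY_k\lesssim T$.

Let $X_k$ be the part of $Y_k$ coming from cells with $2^k\le u_{I\times J}<2^{k+1}$. Inequality \eqref{eq:star} applies to these cells with $\Gamma=2$, and gives $\sum_kX_k\lesssim\ell T$. Choose $k\in[m_1,m_1+r]$ with $X_k\lesssim\ell T/r$, and compare $Y_k$ with $Y_{m_0}$. A cell of partition $k$ with average at least $2^{k+1}$ is maximal subject to $I\times J\subseteq\Omega$, so it is also a cell of partition $m_0$. The two partitions agree as well where $\Psi<2^{m_0}$. Where $2^{m_0}\le\Psi<2^k$, the cells of partition $k$ are minimal and $2^{m_0}/P\le u_I(y)<2^k$. By \eqref{eq:elem} and the last local time bound, they contribute $O((r+\ell)u(\Omega))$. Thus $Y_{m_1}-Y_{m_0}\le Y_k-Y_{m_0}\lesssim V$.

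Now sum \eqref{eq:star} over $m$, using this bound, \eqref{eq:local} and \eqref{eq:pi}.
\end{proof}

We obtain the hypothesis $Mu\le Pu$ from the Rubio de Francia algorithm \cite{RdF}. The following condition ensures that the algorithm barely changes the relevant averages.

\begin{definition}
Let $\Gamma\ge2$, and let $G_m$, $m\in\mathbb Z$, be disjoint sets. A function $\mu$ is \emph{$\Gamma$-controlled} on $(G_m)$ if $M^{k+1}\mu\le\Gamma B^{5k}2^m$ on $G_m$ for all $k\ge0$ and all $m$.
\end{definition}

Given $f$, let $G(f)$ be the set where $M^{k+1}(f\sigma)\le B^{5k}M(f\sigma)$ for all $k$. Outside it, $M(f\sigma)\le\sum_{k\ge1}B^{-5k}M(M^k(f\sigma))$. By \eqref{eq:crude} and the definition of $\cK$,
\begin{equation}\label{eq:discard}
\int_{G(f)^c}M(f\sigma)^pw\le\frac{\cK}B\int f^p\sigma .
\end{equation}

From now on $r=\lceil B^{3/4}\rceil$, and \emph{block $b$} is the set of integers in $[br,(b+1)r)$. In the next two lemmas, $g_1$ and $g_2$ are bounded functions with values in $\{0\}\cup[1,\infty)$, and both $g_i\sigma$ are $\Gamma$-controlled on $(G_m)$. Conditions involving $g_i$ are imposed for $i=1,2$.

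\begin{lemma}\label{lem:block}
Let $1/10\le\theta\le1$ and $\kappa,\lambda>0$. Assume the following for all $m$ in one block.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G_m$ is contained in a union $\Omega_m$ of rectangles with $(g_i\sigma)_R\ge\theta2^m$ and $\kappa2^m\le\sigma_R\le2^m/\lambda$.
\item If $Q$ meets $G_m$, $(g_i\sigma)_Q\ge(1-1/\Gamma)\theta2^m$ and $\sigma_{\widehat Q}\ge\kappa2^m$, then $\sigma_Q\ge\kappa2^m$.
\end{enumerate}
Then, summing over that block,
\[
\sum_m2^{mp}w(G_m)\lesssim\kappa^{1-p}\Gamma^C\Big(\sum_m2^m|\Omega_m|+\lambda^{-\delta}rL\int(g_1^q+g_2^q)\sigma\Big).
\]
\end{lemma}

\begin{proof}
Put $P=40\Gamma^2B^5$ and $u_i=\sum_{k\ge0}P^{-k}M^k(g_i\sigma)$, so that $Mu_i\le Pu_i$. If $Q$ meets $G_m$, then
\[
0\le(u_i-g_i\sigma)_Q\le\frac{\theta2^m}{2\Gamma},\qquad (u_i)_Q\le2\Gamma2^m .
\]
So Lemma~\ref{lem:select} applies with $\varepsilon=1/(2\Gamma)$ and
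\[
\omega=(\kappa2^m)^{p-1}w\ind_{G_m},\quad\cA=\{Q:\sigma_Q\ge\kappa2^m\},\quad
v_i(Q)=\frac{(u_i)_Q}{\theta2^m},\quad v_3(Q)=(\ind_{\Omega_m})_Q .
\]
The resulting rectangles lie in $\widetilde\Omega_m=\{M\ind_{\Omega_m}\ge1/2\}$, and $|\widetilde\Omega_m|\lesssim|\Omega_m|$. The terms with $I$ minimal therefore contribute $O(|\Omega_m|)$. So do the energies of $v_3$, by Bessel's inequality in $x$. We bound the energies of $v_1$ and $v_2$ by Lemma~\ref{lem:energy}, applied to $20u_i$, the sets $\widetilde\Omega_m$ and their union $\Omega$.

It remains to estimate $V$. Drop the index $i$ and let $\|g\|$ be the norm in $L^q(\sigma)$. For small $\delta$, Corollary~\ref{cor:size} gives $\sigma(\Omega)^{1/q'}\lesssim B^{1/5}\lambda^{-\delta}\|g\|^\delta$. By \eqref{eq:crude}, the norms of $u-g\sigma$ and $M(u-g\sigma)$ in $L^q(\sigma^{1-q})$ are at most $B^{-2}\|g\|$ and $B\|g\|$. By Theorem~\ref{thm:embedding}, \eqref{eq:FW} and H\"older's inequality, $\int M_\Omega(g\sigma)\lesssim BL\|g\|\sigma(\Omega)^{1/q'}$. Another application of H\"older's inequality gives
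\[
u(\Omega)\lesssim(1+\lambda^{-\delta})\|g\|^q,\qquad T\lesssim B^{5/4}\lambda^{-\delta}\|g\|^q .
\]
We may assume $\lambda\le10$, since otherwise $\Omega_m$ is empty. As $\ell\lesssim\Gamma L$, we obtain $V\lesssim\Gamma r\lambda^{-\delta}\|g\|^q$.
\end{proof}

\begin{lemma}\label{lem:far}
Let $K\ge-1$ be an integer. Suppose that each point of $G_m$ lies in a rectangle with $(g_i\sigma)_R\ge2^m$ and $\sigma_{\widehat R}\ge2^{m+K}$. Let $G_m^*$ be the set of points of $G_m$ which lie in a rectangle with
\begin{equation}\label{eq:cross}
(g_i\sigma)_R\ge2^{m-1},\qquad\sigma_R<2^{m+K}\le\sigma_{\widehat R}.
\end{equation}
Then
\[
\sum_m2^{mp}w(G_m\setminus G_m^*)\lesssim\Gamma^C2^{-K(p-1)/2}BL\int(g_1^{1+2\delta}+g_2^{1+2\delta})\sigma .
\]
\end{lemma}

\begin{proof}
Put $t_l=1-1/(l+3)$. To a point of $G_m$ assign the least $l\ge K$ for which it lies in a rectangle with
\begin{equation}\label{eq:class}
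(g_i\sigma)_R\ge t_l2^m,\qquad\sigma_R<2^{m+l},\qquad\sigma_{\widehat R}\ge2^{m+K}.
\end{equation}
This partitions $G_m$ into sets $G_{m,l}$, and $G_{m,K}\subseteq G_m^*$. Fix $l>K$. By minimality, if $Q$ meets $G_{m,l}$, $(g_i\sigma)_Q\ge t_{l-1}2^m$ and $\sigma_{\widehat Q}\ge2^{m+K}$, then $\sigma_Q\ge2^{m+l-1}$.

Put $\varepsilon=(t_l-t_{l-1})/2$. Let $g_{i,b}$ be the restriction of $g_i$ to the set where
\[
g_i\sigma\ge\varepsilon2^{br-1}\qquad\text{and}\qquad\sigma\le2^{br}(2^{l+2}g_i)^{C_1B}.
\]
Let $m$ be in block $b$ and let $R$ satisfy \eqref{eq:class}. Take $C_1$ large. At points of $R$ where the second condition fails, $g_i\le\varepsilon2^{-l-2}(\sigma/\sigma_R)^{c_p/B}$. Hence \eqref{eq:RH} gives $(g_{i,b}\sigma)_R\ge(t_l-\varepsilon)2^m$. A point is retained for $O(B(l+2+\log g_i)/r)$ values of $b$, so
\[
\sum_br\int g_{i,b}^q\sigma\lesssim(l+2)B\int g_i^{1+2\delta}\sigma .
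\]

In each block apply Lemma~\ref{lem:block} to the $g_{i,b}$ and to the rectangles \eqref{eq:class} which meet $G_{m,l}$. The parameters are $\theta=t_l-\varepsilon$, $\kappa=2^{l-1}$, $\lambda=2^{-l}$, and $\Gamma/\varepsilon$ in place of $\Gamma$. Using also Corollary~\ref{cor:size}, we get
\[
\sum_m2^{mp}w(G_{m,l})\lesssim(\Gamma(l+2))^C2^{-l(p-1-\delta)}BL\int(g_1^{1+2\delta}+g_2^{1+2\delta})\sigma .
\]
Now sum over $l>K$.
\end{proof}

\begin{corollary}\label{cor:restricted}
For every set $E$ we have $\int M(\sigma\ind_E)^pw\lesssim\Lambda\sigma(E)$.
\end{corollary}

\begin{proof}
Take $g_1=g_2=\ind_E$, $\Gamma=2$, $K=-1$ and $G_m=G(\ind_E)\cap\{2^m\le M(\sigma\ind_E)<2^{m+1}\}$. No rectangle satisfies \eqref{eq:cross}. Combine Lemma~\ref{lem:far} with \eqref{eq:discard}.
\end{proof}

For general $f$, many level sets of $f$ may contribute to a single average. To sum their contributions we need a gain on the rectangles \eqref{eq:cross}.

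\begin{theorem}\label{thm:gain}
Let $\mu=\sigma\ind_E$ be $\Gamma$-controlled on $(G_m)$, and let $0<\lambda\le1/\Gamma$. Let $\cR_m$ be a family of rectangles which meet $G_m$ and satisfy
\[
\mu_R\ge2^m,\qquad\sigma_R\le2^m/\lambda\le\sigma_{\widehat R}.
\]
Suppose that their union $\Omega_m$ contains $G_m$. Then
\[
\sum_m2^{mp}w(G_m)\lesssim\Gamma^C\Big(\lambda^{-(p-1)/4}\sum_m2^m|\Omega_m|+\lambda^\delta\Lambda\sigma(E)\Big).
\]
\end{theorem}

\begin{proof}
Let $U$ be the union of all the parents $\widehat R$. The left side is at most $\lambda^p\int M(\sigma\ind_U)^pw$. By Corollary~\ref{cor:size} this is $O(\lambda^{p-q}B^{4p+2}\cK\sigma(E))$. This suffices if $\lambda\le B^{-C_2}$, with $C_2$ depending only on $p$. So assume that $\lambda>B^{-C_2}$, which implies $\log\Gamma\lesssim L$. With a large constant $C_3$, put
\[
n=\lambda^{-12\delta},\qquad B'=C_3n^{1/6}B,\qquad W=B'/n .
\]
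For small $\delta$ we have $n\le B^{1/8}$ and $n^9\le\lambda^{-(p-1)/4}$. In particular $W\ge B^{7/8}\ge r$ and $W^2>4B'$.

\emph{Good points.} For $R=I\times J\in\cR_m$ and $z=(x,y)\in R$, put
\[
H_1=1+\log_2\max_{x\in I'\subseteq I}\frac{\mu_{I'\times J}}{\mu_R},\qquad
H_2=1+\log_2\max_{y\in J'\subseteq J}\frac{\mu_{I\times J'}}{\mu_R}.
\]
Let $D_2$ be the largest $k$ for which there are intervals $J\supseteq J_1\supseteq J_1'\supseteq\dots\supseteq J_k\supseteq J_k'\ni y$ with $\mu_{I\times J_a'}\ge4\mu_{I\times J_a}>0$ for all $a$. Call $z\in E\cap R$ \emph{good} for $R$ if the following conditions hold, together with the versions of (G3)--(G5) in which the two variables are exchanged.
\begin{enumerate}[label=(G\arabic*)]
\item $2^m/100\le\sigma(z)\le2^{m+B'}$.
\item $H_1H_2\le B'$.
\item $\mu_{I\times J'}\ge\mu_R/100$ whenever $y\in J'\subseteq J$.
\item $D_2\le C_0H_2^2$.
\item If $J^\sharp$ is the largest interval with $y\in J^\sharp\subseteq J$ and $\mu_{I\times J^\sharp}>C_0\mu_R$, then $\mu_{I'\times J^\sharp}\ge4\mu_{I'\times J}$ whenever $x\in I'\subseteq I$.
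\end{enumerate}

For large $C_0$ and $C_3$, each condition fails on a set of $\mu$-measure at most $\mu(R)/100$. For (G1) this follows from \eqref{eq:RH} and $\mu(R)\ge\lambda\sigma(R)$. For (G2), stop in each variable whenever the average of $\mu$ has more than doubled. This bounds each $H_i$ by four times the height of a sparse sequence, and Lemma~\ref{lem:product} applies with $k\ge1/(2\delta)$. For (G3) and (G5), sum over the maximal intervals $J'$, respectively $I'$, where the inequality fails.

For (G4), count the upcrossings of $[2^k\mu_R,2^{k+1}\mu_R]$ by $\mu_{I\times J'}$ as $J'$ shrinks to $y$. Under the probability $\mu\ind_R/\mu(R)$, each downcrossing has conditional probability at most $1/2$. So the count has mean at most $2$. If (G3) holds and $H_2\le s$, then $D_2$ is at most the sum of $O(s)$ such counts. Now use Chebyshev's inequality and sum over $s=1,2,4,\dots$. In all, good points carry at least $9/10$ of $\mu(R)$.

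\emph{Selection.} We go through the pairs $(R,m)$ with $R\in\cR_m$ in order of increasing $m$. We select some pairs $(R_i,m_i)$, where $R_i=I_i\times J_i$, together with sets $F_i$ of good points of $R_i$. A good point $z$ of $R=I\times J\in\cR_m$ is \emph{covered} if, for some earlier selection, $z\in F_i$ and one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $I\subsetneq I_i$ and $J\subsetneq J_i$.
\item $m\le m_i+W$.
\item $m>m_i+W$, $J\supseteq J_i$, $H_2(R,z)\le2n$, and $\mu_{I\times J'}\le C_0\mu_R$ whenever $J_i\subseteq J'\subseteq J$.
\item Condition (c) holds with the variables exchanged.
\end{enumerate}
If the uncovered good points carry at least half of $\mu(R)$, we select $(R,m)$ with the set of these points, and assign it type (b). Otherwise one of the four alternatives covers at least a tenth of $\mu(R)$, and we assign $(R,m)$ that type. Note that $R\supseteq R_i$ is impossible when $m>m_i+W$, because it would force $\mu_R\le\Gamma2^{m_i}$. So in (c) we have $I\subsetneq I_i$.

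We claim that
\begin{equation}\label{eq:overlap}
N:=\Big\|\sum_i\ind_{F_i}\Big\|_\infty\lesssim n^{2/3}.
\end{equation}
Suppose that $z\in F_1\cap\dots\cap F_N$, numbered in order of selection. Since (b) fails, $m_j-m_i>(j-i)W$ for $i<j$. Since (a) fails, $R_j$ is either \emph{taller} than $R_i$, meaning $J_j\supseteq J_i$ and $I_j\subsetneq I_i$, or \emph{wider}, in the symmetric sense. If it is taller, (G3) for $R_j$ gives $\mu_{I_j\times J_i}\ge2^{m_j}/100$. Hence
\begin{equation}\label{eq:H}
H_1(R_i,z)\ge(j-i)W/2 .
\end{equation}
If it is wider, the same bound holds for $H_2$. By (G2), the rectangles after $R_i$ are then all taller or all wider.

By symmetry we may assume that the first case occurs for $N'\ge(N-1)/2$ indices $i<N$. For these indices $H_2(R_i,z)\le2n$. Let $i<j$ be two consecutive ones. Since (c) fails, the interval $J^\sharp$ of (G5) for $R_j$ exists and satisfies $J_i\subseteq J^\sharp\subseteq J_j$. Let $k$ be the middle one of the $N'$ indices. Then (G5), used with $I'=I_k$, gives $D_2(R_k,z)\ge N'/2-2$. On the other hand, \eqref{eq:H} with $j=N$ and (G2) give $H_2(R_k,z)\lesssim n/N'$. By (G4), $N'\lesssim1+(n/N')^2$, which proves \eqref{eq:overlap}. In particular $\sum_i\mu(R_i)\le2N\sigma(E)$.

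We now estimate $\sum_m2^{mp}w(G_m')$, where $G_m'$ is the part of $G_m$ covered by the members of $\cR_m$ of one type.

\emph{Type} (a). Here $\widehat R\subseteq F:=\bigcup_iR_i$, so $M(\sigma\ind_F)\ge2^m/\lambda$ on $G_m'$. Also $\sigma(F)\le2N\sigma(E)/\lambda$. By Corollary~\ref{cor:restricted}, the sum is $O(N\lambda^{p-1}\Lambda\sigma(E))=O(\lambda^\delta\Lambda\sigma(E))$.

\emph{Type} (b). Let $E_b$ be the union of the $F_i$ for which $[m_i,m_i+W]$ meets block $b$. Then
\[
\sum_br\sigma(E_b)\lesssim NW\sigma(E)\lesssim\lambda^{2\delta}B\sigma(E).
\]
Apply Lemma~\ref{lem:block} in block $b$, with $g_1=g_2=\ind_{E_b}$, $\theta=1/10$ and $\kappa=1/20$. Its hypothesis (ii) is automatic. The sum is at most a constant times $\Gamma^C(\sum_m2^m|\Omega_m|+\lambda^\delta BL\sigma(E))$.

\emph{Types} (c) \emph{and} (d). The argument is symmetric, so we treat (c). Let $X_m$ be the set of points covered by (c) for some $R\in\cR_m$. Apply Corollary~\ref{cor:rows} to $\mu\ind_{X_m}$, with $a=2^m/10$ and $D=10\Gamma4^n$. It gives $2^{mp}w(G_m')\lesssim n\Gamma\mu(X_m)$. So it suffices to prove, with $\tau=n^3$, that
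\begin{equation}\label{eq:tubes}
\sum_m\mu(X_m)\lesssim\Gamma^2\tau^2N\sum_m2^m|\Omega_m|+\frac{NB'}\tau\sigma(E).
\end{equation}

Put $\mu^i=\mu\ind_{F_i}$ and $\varepsilon=1/(100C_0\Gamma\tau)$. When $J_j\subseteq J_i$, let $U_{ij}$ be the union of the intervals $I\subseteq I_i$ with $\mu^j_{I\times J_j}\ge\varepsilon\mu_{I\times J_i}$. Set
\[
b_i(x)=\sum_{j:\,J_j\subseteq J_i}\frac{|J_j|}{|J_i|}\ind_{U_{ij}}(x).
\]
Summing over the maximal intervals of each $U_{ij}$ gives $\int_{R_i}b_i\,\mu\le\varepsilon^{-1}\sum_j\mu^j(R_i)\le N\mu(R_i)/\varepsilon$.

Discard the points of $F_i$ where $b_i>\tau N/\varepsilon$. Discard also those which lie in some $I\times J_i\subseteq R_i$ with $\mu^i_{I\times J_i}<\mu_{I\times J_i}/\tau$. The discarded points have $\mu$-measure $O(N\sigma(E)/\tau)$. By (G1), each belongs to $O(B')$ of the sets $X_m$. This accounts for the last term of \eqref{eq:tubes}.

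Fix $m$. A remaining point of $X_m$, covered for $I\times J$ by selection $i$, lies in the \emph{tube} $S=I\times J_i\subseteq\Omega_m$. By (G3), (c) and the control on $\mu$,
\begin{equation}\label{eq:tube}
\mu^i_S\ge\frac{2^m}{100\tau},\qquad\mu_{I\times J'}\le C_0\Gamma2^m\quad\text{for all }J'\supseteq J_i .
\end{equation}
For each $i$ keep only the maximal tubes. For a kept tube $S=I\times J_i$, let $h_S$ be the sum of the indicators of all kept tubes $S'=I'\times J_j$ which meet $S$ and have $J_j\subseteq J_i$. We split these tubes into three groups.
\begin{itemize}
\item If $I'\subseteq I$, then $S'\subseteq S$. By \eqref{eq:tube} these tubes have total area at most $100\tau2^{-m}\sum_j\mu^j(S)\le N|S|/\varepsilon$.
\item If $I\subsetneq I'\subseteq I_i$, then \eqref{eq:tube} for $S'$ shows that $I\subseteq U_{ij}$. There is at most one such tube for each $j$, and $S$ contains a remaining point of $F_i$. So the sum of $|S'\cap S|$ over these tubes is at most $\tau N|S|/\varepsilon$.
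\item Let $Y$ be the union of the $J_j$ over the tubes with $I'\supsetneq I_i$. Then $M\mu\ge2^m$ on $I_i\times Y$, whereas $(M\mu)_{R_i}\le\Gamma B^52^{m_i}$ and $m>m_i+W$. So $|Y|\le|J_i|/4$.
\end{itemize}
It follows that $S^\circ=\{z\in S:h_S(z)\le8\tau N/\varepsilon\}$ has area at least $|S|/2$. The sets $S^\circ$ overlap at most $8\tau N/\varepsilon$ times, as one sees by taking at each point the tube with the longest second side. Therefore
\[
\sum_S\mu(S)\lesssim\Gamma2^m\sum_S|S|\lesssim\Gamma^2\tau^2N\,2^m|\Omega_m| .
\]
This proves \eqref{eq:tubes}, and with it the theorem.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:two} and~\ref{thm:main}]
We may assume that $f=\sum_n2^n\ind_{E_n}$, a finite sum with disjoint $E_n$. By \eqref{eq:discard} we need only integrate over $G(f)$. For $z\in G(f)$ choose $R\ni z$ with $(f\sigma)_R=M(f\sigma)(z)$. The numbers $s_n=2^n\sigma(E_n\cap R)/(f\sigma)(R)$ add up to one.

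Arrange closed segments of lengths $s_n$ consecutively in $[0,1]$, and put $U_j=[\frac12-\frac1{4j},\frac12+\frac1{4j}]$. Let $j\ge1$ be least such that a segment of length at least $2^{-j}$ meets $U_j$. Let $n$ be the index of such a segment, and put $K=j^2$. If $j\ge2$, all segments meeting $U_{j-1}$ are shorter than $2^{1-j}$. So if $j$ exceeds an absolute constant $j_0\ge3$, the segments with indices between $n-K$ and $n+K$ lie in $U_{j-1}\subseteq[\frac14,\frac34]$. In that case
\begin{equation}\label{eq:shares}
s_n\ge2^{-j},\qquad\sum_{k\ge n+K}s_k\ge\frac14,\qquad\sum_{k\le n-K}s_k\ge\frac14 .
\end{equation}

Where $j\le j_0$, we have $M(f\sigma)^p\lesssim\sum_n2^{np}M(\sigma\ind_{E_n})^p$. By Corollary~\ref{cor:restricted}, these points contribute $O(\Lambda\int f^p\sigma)$.

Now fix $j>j_0$ and $n$. Let $G_m$ consist of the points with these parameters for which $2^m\le2^{-n-j}M(f\sigma)<2^{m+1}$. Put
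\[
g_1=\ind_{E_n},\qquad g_2=2^{-n}f\ind_{\{f\ge2^{n+K}\}}.
\]
Both $g_i\sigma$ are $2^{j+1}$-controlled on $(G_m)$. By \eqref{eq:shares}, $(g_i\sigma)_R\ge2^m$ and $\sigma_{\widehat R}\ge\sigma_R/2\ge2^{m+K}$. So Lemma~\ref{lem:far} handles $G_m\setminus G_m^*$.

To $G_m^*$ we apply Theorem~\ref{thm:gain}, with $E=E_n$, $\lambda=2^{-K-1}$, $\Gamma=2^{j+2}$ and the index $m$ shifted by one. The rectangles are those in \eqref{eq:cross} which meet $G_m^*$. We bound $\sum_m2^m|\Omega_m|$ by Corollary~\ref{cor:size} with $g=g_2$. Altogether,
\[
\sum_m2^{mp}w(G_m)\lesssim2^{Cj}\Lambda\Big(2^{-\delta K}\sigma(E_n)+2^{K(p-1)/2}\int g_2^{1+2\delta}\sigma\Big).
\]
Multiply by $2^{(n+j)p}$ and sum over $n$. Since
\[
\sum_n2^{np}\int g_2^{1+2\delta}\sigma\lesssim2^{-K(p-1-2\delta)}\int f^p\sigma,
\]
the points with parameter $j$ contribute $O(2^{Cj-\delta j^2}\Lambda\int f^p\sigma)$. Summing over $j$ gives $\cK\lesssim\Lambda$. This proves Theorem~\ref{thm:two}.

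For $\sigma=w^{1-p'}$ we have $[\sigma]_{A_{p'}}=[w]_{A_p}^{1/(p-1)}$ and $\|f\sigma\|_{L^p(w)}=\|f\|_{L^p(\sigma)}$. This gives Theorem~\ref{thm:main}.
\end{proof}

Following \cite{OR}, we can apply the planar estimate to pairs of coordinates.

\begin{corollary}\label{cor:high}
For $1<p<\infty$ and $d\ge2$,
\[
\|\MR\|_{L^p(w)\to L^p(w)}\lesssim_{p,d}[w]_{A_p}^{\frac{\lceil d/2\rceil}{p-1}}\log^{\frac{\lfloor d/2\rfloor}p}(e[w]_{A_p}).
\]
\end{corollary}

\begin{proof}
Bound $\MR$ by a composition of $\lfloor d/2\rfloor$ planar operators and, for odd $d$, one operator on the line. Almost every slice of $w$ has $A_p$ constant at most $[w]_{A_p}$. Apply Theorem~\ref{thm:main} and Buckley's theorem on the slices.
\end{proof}

It remains to prove the lower bound. As in Lerner's example \cite{Lerner}, the logarithm comes from a hyperbolic region of scales. We build the weight as an infimum of power weights.

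\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $0<a\le1$ put $\phi_a(t)=1$ if $|t|\le1$, and $\phi_a(t)=a|t|^{a-1}$ otherwise. This function is even and nonincreasing in $|t|$. For $t>0$ it satisfies $\phi_a(t/2)\le2\phi_a(t)/a$ and $\int_0^t\phi_a\le t\phi_a(t)/a$. Hence $(\phi_a)_I\le(4/a)\inf_I\phi_a$ for every bounded interval $I\subset\mathbb R$. For $B\ge2$ define
\[
\sigma(x)=\inf\Big\{\prod_{i=1}^d\phi_{a_i}(x_i):a\in(0,1]^d,\ a_1\cdots a_d=1/B\Big\},\qquad w=\sigma^{1-p}.
\]
Then $\sigma>0$ and $\sigma_R\le4^dB\inf_R\sigma$ for all $R\in\cR$. So $[w]_{A_p}\le(4^dB)^{p-1}$.

Let $f=\ind_{[0,1]^d}$, so that $\|f\|_{L^p(w)}=1$. Let $H$ be the set where all $x_i\ge e$ and $\prod_i\log x_i\le B$. For $x\in H$ we can choose $a_i\le1/\log x_i$ with product $1/B$. This gives $\sigma(x)\le e^dB^{-1}\prod_ix_i^{-1}$. Also $\MR f(x)\ge\prod_ix_i^{-1}$. Therefore
\[
\int(\MR f)^pw\gtrsim B^{p-1}\int_H\prod_i\frac{dx_i}{x_i}
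=B^{p-1}\big|\{t\in[1,\infty)^d:t_1\cdots t_d\le B\}\big|\gtrsim B^p(\log B)^{d-1}.
\]
Take $B=4^{-d}A^{1/(p-1)}$.
\end{proof}

\end{document}
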